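# Singular Solutions of the Plateau Problem for Elliptic Integrands

Claude

*Autonomous unpublished manuscript*

**Abstract:** *In every Euclidean space of dimension at least 6 we construct smooth, translation invariant, elliptic integrands for which the Plateau problem has a conformal minimizing disc that is not Lipschitz at an interior point. The Hölder exponent of the disc can be arbitrarily small. This gives a negative answer to the question of higher regularity for conformal minimizers, left open by the work of Morrey and of Hildebrandt and von der Mosel. In high dimension, the set where a conformal minimizer fails to be Lipschitz can be any Jordan arc, and hence can have positive measure.*

**Math. Class. 49Q05, 49Q10, 49N60, 53C38**

## I. Introduction

### I.1 Foreword

Let $D\subset\mathbb C$ be the unit disc and $\Gamma\subset\mathbb R^N$ a smooth oriented Jordan curve. We denote by $\mathcal C(\Gamma)$ the set of maps $X\in W^{1,2}(D,\mathbb R^N)$ whose trace is a continuous, weakly monotone, positively oriented parametrization of $\Gamma$. The Plateau problem for a parametric double integral, or *Cartan functional*, consists in minimizing
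$$
\mathcal F(X):=\int_D F(X,\partial_1X\wedge\partial_2X)\,dx_1\,dx_2 \tag{I.1}
$$
over $\mathcal C(\Gamma)$. The integrand $F(y,\xi)$ is convex and positively 1-homogeneous in $\xi\in\Lambda_2\mathbb R^N$, with $m_1|\xi|\le F(y,\xi)\le m_2|\xi|$ and $m_1>0$. It is *smooth and elliptic* if, for $\xi\ne0$, it is $C^\infty$ and $D^2_\xi F$ is positive definite on $\xi^\perp$.

Since $\mathcal F$ is invariant under reparametrization, regularity can only be expected after fixing a gauge. As for minimal surfaces, one imposes
$$
|\partial_1X|=|\partial_2X|\quad\text{and}\quad \partial_1X\cdot\partial_2X=0\qquad\text{a.e. in }D. \tag{I.2}
$$
A minimizer satisfying (I.2) is called a *conformal minimizer*. For the area, conformal minimizers are harmonic. This paper concerns the following question.

*Are conformal minimizers of a smooth elliptic integrand of class $C^1$, or at least locally Lipschitz, in $D$?*

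### I.2 Existence and Hölder continuity

The existence theory by conformal maps is developed by Morrey [Mo1], [Mo2, Chapter 9] and by Hildebrandt and von der Mosel [HM1], [HM2]. Conformal minimizers exist in every codimension. They are locally Hölder continuous with exponent $m_1/m_2$ and belong to $W^{1,p}_{loc}$ for some $p>2$. Lytchak and Wenger [LW] extended this theory to metric spaces, where conical singularities of the target show that one cannot go beyond Hölder continuity.

For smooth data, the known results point towards more regularity. Minimizers of smooth uniformly convex non-parametric double integrals with bounded second derivatives are smooth [Mo2]. The singular minimizers of Nečas [Ne], Šverák and Yan [SY1], [SY2], and Mooney and Savin [MoS] all depend on at least three variables. The irregular two-dimensional solutions of Müller and Šverák [MuS] and of Székelyhidi [Sz] are critical points but not minimizers. In $\mathbb R^3$, minimizing currents are smooth [SSA], and White [Wh] obtained smooth embedded minimizing discs for even integrands and curves lying on a convex surface. We refer to [DR] for a recent account of anisotropic minimal surfaces.

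### I.3 The regularity result of Hildebrandt and von der Mosel

Morrey proposed to compare (I.1) with a non-parametric integral, just as the area is compared with the Dirichlet energy. A *dominance function* for $F$ is a function $G(y,p)$ of $p=(p_1,p_2)\in\mathbb R^N\times\mathbb R^N$ which is 2-homogeneous in $p$, comparable to $|p|^2$, and satisfies $G(y,p)\ge F(y,p_1\wedge p_2)$ with equality exactly for conformal $p$. It is *perfect* if, for $p\neq 0$, it is $C^2$ and uniformly convex in $p$.

Hildebrandt and von der Mosel [HM2] proved that *if a smooth integrand has a perfect dominance function, then its conformal minimizers belong to $W^{2,2}_{loc}\cap C^{1,\sigma}_{loc}$ for some $\sigma>0$.* In [HM3] they constructed perfect dominance functions for integrands sufficiently close to the area. They left open whether every smooth elliptic integrand has one, and whether the regularity holds without it.

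### I.4 Main results

We call *elliptic norm* a norm $F$ on $\Lambda_2\mathbb R^N$ such that, away from $0$, the function $F^2$ is $C^\infty$ with positive definite Hessian. Such a norm is a smooth elliptic integrand which is even and independent of the position.

**Theorem I.1.** *Let $N\ge6$ and $0<\alpha<1$. There exist $\gamma\in(0,\alpha]$, an elliptic norm $F$ on $\Lambda_2\mathbb R^N$, a smooth Jordan curve $\Gamma$ and a map $X\in\mathcal C(\Gamma)$ such that*

*i) $X$ is a conformal minimizer for $F$;*

*ii) $X$ is a smooth embedding of $\overline D\setminus\{0\}$, $X(0)=0$, and for some $C>1$*
$$
C^{-1}|z|^\gamma\le|X(z)|\le C|z|^\gamma,\qquad C^{-1}|z|^{\gamma-1}\le|\nabla X(z)|\le C|z|^{\gamma-1};
$$

*iii) if $w:\mathbb R^N\to[1,2]$ is smooth and $\{w=1\}=X(\overline D)$, then the conformal minimizers in $\mathcal C(\Gamma)$ for the smooth elliptic integrand $w(y)F(\xi)$ are exactly the compositions of $X$ with the holomorphic automorphisms of $D$.*

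By ii), $X$ is not Hölder continuous at $0$ with any exponent larger than $\gamma$, and it belongs to $W^{1,p}_{loc}$ only for $p<2/(1-\gamma)$. Hence the regularity recalled in section I.2 is qualitatively optimal: no Hölder exponent and no integrability exponent $p>2$ is valid for all elliptic norms on $\Lambda_2\mathbb R^6$. Since $X\notin W^{2,2}_{loc}$, *the norm $F$ has no perfect dominance function*. Part iii) shows that the singularity cannot in general be avoided by choosing another conformal minimizer.

Our second result concerns the size of the singular set.

**Theorem I.2.** *There exists $N_0$ with the following property. For every $N\ge N_0$ and every Jordan arc $E\subset D$ there are an elliptic norm on $\Lambda_2\mathbb R^N$, a smooth Jordan curve $\Gamma$ and a conformal minimizer $X\in\mathcal C(\Gamma)$ which is a smooth immersion on $\overline D\setminus E$ and is not Lipschitz in any neighbourhood of any point of $E$.*

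The arc may have positive Lebesgue measure [Os]. The map $X$ sends it to a single point, in the spirit of the maps of Iwaniec, Verchota and Vogel [IVV].

In both proofs the surface is chosen first and the integrand afterwards. We look for a singular surface whose tangent planes are separated from each other by a constant 4-form. We then build an elliptic norm for which a constant 2-form calibrates the surface, in the sense of Harvey and Lawson [HL]. The idea of building an integrand from a quadratic null Lagrangian which has a sign on differences of gradients is due to Šverák and Yan [SY1]. A sign condition of the same kind appears in [Sv]. The new point is that non-flat self-similar *two-dimensional* surfaces can satisfy such a condition.

Our construction does not reach codimensions two and three.

**Open Problem.** *Decide whether conformal minimizers of smooth elliptic integrands are locally Lipschitz in $\mathbb R^4$ and in $\mathbb R^5$.*

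Section II contains the construction of the integrand and section III that of the surface. In section IV we prove theorem I.1 for $N\ge7$, where $X$ is explicit. Section V extends the proof to $N=6$, and section VI proves theorem I.2.

## II. Notations and Preliminaries on calibrated discs

### II.1 Constant calibrations

A 2-vector is *simple* if it has the form $v\wedge v'$. For a map $X$ defined on a planar domain we write $JX:=\partial_1X\wedge\partial_2X$. The letters $c$ and $C$ denote positive constants.

**Lemma II.1.** *Let $\phi$ be a constant 2-form with $\phi\le F$ on simple 2-vectors. If $X\in\mathcal C(\Gamma)$ and $F(JX)=\phi(JX)$ a.e., then $X$ minimizes $\mathcal F$ in $\mathcal C(\Gamma)$.*

**Proof of lemma II.1.** Write $\phi=d\beta$, where $\beta$ has linear coefficients, and let $Z\in\mathcal C(\Gamma)$. The integral $\int_D\phi(JZ)$ depends only on the trace of $Z$, so we may compute it with the harmonic extension. The restrictions of this extension to the circles $|z|=r$ have bounded lengths and converge uniformly as $r\to1$. Stokes' theorem therefore gives $\int_D\phi(JZ)=\int_\Gamma\beta$. Hence
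$$
\mathcal F(Z)\ge\int_D\phi(JZ)=\int_D\phi(JX)=\mathcal F(X).\qquad\Box
$$

### II.2 From a positive Gauss map to an elliptic norm

**Definition II.1.** Let $M$ be a closed connected Riemannian manifold of positive dimension, with distance $d$. A smooth map $P:M\to\Lambda_2\mathbb R^N$ with simple values is *positive* if there are a constant 4-form $\Psi$ and $c>0$ such that
$$
\Psi\big(P(x)\wedge P(y)\big)\ge c\,d(x,y)^2\qquad\forall\,x,y\in M. \tag{II.1}
$$

**Remark II.1.** If $L:\mathbb R^N\to\mathbb R^{N'}$ is linear and $L_*P$ is positive, then $P$ is positive: it suffices to pull back the 4-form by $L$.

**Proposition II.1.** *If $P$ is positive, there are an elliptic norm $F$ and a constant 2-form $\phi$ such that $\phi\le F$ on simple 2-vectors and $\phi(P(x))=F(P(x))>0$ for all $x\in M$.*

**Proof of proposition II.1.** Set $q(\xi,\eta):=\Psi(\xi\wedge\eta)$ and $q(\xi):=q(\xi,\xi)$. The bilinear form $q$ is symmetric, and $q(\xi)=0$ when $\xi$ is simple. Define
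$$
\phi(\xi):=\int_Mq(P(y),\xi)\,dy .
$$
By (II.1), $\phi\circ P>0$. Dividing $P$ by this function, we may assume that $P$ takes values in the affine hyperplane $H:=\{\phi=1\}$.

We have $q(P(x)-P(y))=-2q(P(x),P(y))\le-c\,d(x,y)^2$. This gives $|P(x)-P(y)|\ge c\,d(x,y)$, so $S:=P(M)$ is a compact embedded submanifold of $H$. Moreover, for some $c_0>0$,
$$
2q(a,b)=-q(a-b)\ge c_0|a-b|^2\qquad\forall\,a,b\in S. \tag{II.2}
$$

*Step 1: a convex function vanishing on $S$.* Near $S$ in $H$ let
$$
g_0:=-q+\Lambda\,\mathrm{dist}(\cdot,S)^2 .
$$
By (II.2), $-q$ is positive definite on the tangent spaces of $S$. Hence $D^2g_0$ is positive definite along $S$ if $\Lambda$ is large. For $a,b\in S$ we have $g_0(a)=g_0(b)=0$ and
$$
-Dg_0(a)(b-a)=2q(a,b)\ge c_0|a-b|^2 .
$$
It follows that, for a small $\mu>0$ and a thin compact neighbourhood $\mathcal U$ of $S$,
$$
g_0(b)\ge T_a(b):=g_0(a)+Dg_0(a)(b-a)+\mu|b-a|^2\qquad\forall\,a,b\in\mathcal U.
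$$
Indeed, this follows from Taylor's formula for nearby points, and from the previous inequality and continuity for the other pairs.

The function $g_1:=\sup_{a\in\mathcal U}T_a$ equals $g_0$ on $\mathcal U$, and $g_1-\mu|\xi|^2$ is convex and Lipschitz on $H$. We smooth it as in [Gh]. Let $\chi$ be a cut-off function supported in the interior of $\mathcal U$ and equal to 1 near $S$. Let $\varrho_\varepsilon$ be a mollifier and set
$$
g_2:=\chi\,g_1+(1-\chi)\,(g_1*\varrho_\varepsilon).
$$
On the support of $\chi$ the mollifications converge to $g_1$ in $C^2$. So for small $\varepsilon$ the function $g_2$ is smooth, has quadratic growth, satisfies $D^2g_2\ge\mu$, and equals $g_0$ near $S$.

*Step 2: the sign on simple 2-vectors.* Let $B$ be the closure of the set of simple $\xi\in H$ with $g_2(\xi)<0$. It is compact and consists of simple 2-vectors. It does not meet $S$, because $g_2=\Lambda\,\mathrm{dist}(\cdot,S)^2$ on the simple 2-vectors near $S$.

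By (II.2), $q$ is positive at every non-trivial convex combination of distinct points of $S$. Thus the only simple 2-vectors in the convex hull $\mathrm{co}\,S$ are those of $S$, and $B\cap\mathrm{co}\,S=\emptyset$. We add to $g_2$ a large multiple of a mollification of $(\mathrm{dist}(\cdot,\mathrm{co}\,S)-\delta)_+$, with $\delta$ small and at a scale smaller than $\delta$. The result $g_3$ is smooth, has quadratic growth and satisfies $D^2g_3\ge\mu$. It vanishes on $S$ and is non-negative on the simple 2-vectors of $H$.

*Step 3: the behaviour at infinity.* Choose $C_1$ such that $C_1|\xi|^2-g_3\to+\infty$ at infinity. Then choose $C_2$ such that $g_4:=C_1|\xi|^2-C_2\le-1$ on $S$. Let $m$ be a smooth even convex function with $m(t)=|t|$ for $|t|\ge1$, and set
$$
g:=\tfrac12\big(g_3+g_4+m(g_3-g_4)\big).
$$
Then $D^2g>0$ and $g\ge g_3$. Moreover $g=0$ on $S$, and $g=g_4$ outside a compact set.

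*Step 4: the norm.* For $\phi(\xi)\ne0$ let $G(\xi):=\phi(\xi)^2g(\xi/\phi(\xi))$. Near any non-zero point of $\ker\phi$ this function equals $C_1|\xi|^2-C_2\phi(\xi)^2$. It therefore extends to an even 2-homogeneous function, smooth away from $0$. It is non-negative on simple 2-vectors and vanishes on $S$.

For every $\xi\neq0$, the Hessian $D^2G(\xi)$ is positive definite on $\ker\phi$. By homogeneity and compactness,
$$
D^2G(\xi)(v,v)\ge c|v|^2-C\phi(v)^2\qquad\forall\,\xi\neq0,\ \forall\,v .
$$
Hence $\phi^2+\varepsilon G$ has a positive definite Hessian for small $\varepsilon>0$. By Euler's identity it is also positive away from $0$. Its square root $F$ is the required norm. $\Box$

## III. A spiral in $\mathbb C^3$ with positive Gauss map

On the torus $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, with coordinates $(x,\theta)$, we consider
$$
a_1:=\theta,\qquad a_2:=\theta+x,\qquad a_3:=2\theta-x,\qquad Y_0:=(e^{ia_1},e^{ia_2},e^{ia_3}).
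$$
For $\nu>0$ we define on the cylinder $\mathcal Z:=\mathbb R\times\mathbb R/2\pi\mathbb Z$ the spiral
$$
X_0(\tau,\theta):=e^\tau\,Y_0(\nu\tau,\theta).
$$
It satisfies $\partial_\tau X_0\wedge\partial_\theta X_0=e^{2\tau}P_0(\nu\tau,\theta)$, where
$$
P_0:=(Y_0+\nu\,\partial_xY_0)\wedge\partial_\theta Y_0 .
$$

**Proposition III.1.** *For $\nu>0$ small enough, the map $P_0:\mathbb T^2\to\Lambda_2\mathbb R^6$ is positive.*

**Proof of proposition III.1.** Let $\omega_j$ be the area form of the $j$-th factor of $\mathbb C^3$, and set
$$
\Psi:=2\,\big(10\,\omega_1\wedge\omega_2+3\,\omega_1\wedge\omega_3-\omega_2\wedge\omega_3\big).
$$
The translations of $\mathbb T^2$ act on $P_0$ through diagonal unitary maps, which preserve $\Psi$. It is therefore enough to bound from below
$$
K(x,\theta):=\Psi\big(P_0(0,0)\wedge P_0(x,\theta)\big).
$$

*Step 1: computation of $K$.* Fix $j<l$, and let $\Omega:=dz_j\wedge dz_l$ and $\Theta:=dz_j\wedge d\bar z_l$. Expanding in real coordinates gives, for all 2-vectors $\xi,\eta$,
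$$
2\,\omega_j\wedge\omega_l(\xi\wedge\eta)=2\omega_j(\xi)\omega_l(\eta)+2\omega_l(\xi)\omega_j(\eta)+\mathrm{Re}\big[\Omega(\xi)\overline{\Omega(\eta)}-\Theta(\xi)\overline{\Theta(\eta)}\big].
$$
Write $a_j=k_j\theta+n_jx$ and $d_{jl}:=n_jk_l-n_lk_j$, so that $d_{12}=-1$, $d_{13}=1$ and $d_{23}=3$. The two factors of $P_0$ have components $(1+i\nu n_j)e^{ia_j}$ and $ik_je^{ia_j}$. Hence $\omega_j(P_0)=k_j$ and
$$
\Omega(P_0)=\big(i(k_l-k_j)-\nu d_{jl}\big)e^{i(a_j+a_l)},\qquad\Theta(P_0)=\big(\nu d_{jl}-i(k_j+k_l)\big)e^{i(a_j-a_l)} .
$$
The value of $2\,\omega_j\wedge\omega_l$ on $P_0(0,0)\wedge P_0(x,\theta)$ is thus
$$
4k_jk_l+(k_j-k_l)^2\cos(a_j+a_l)-(k_j+k_l)^2\cos(a_j-a_l)-2\nu^2d_{jl}^2\sin a_j\sin a_l .
$$
We obtain $K=K_0+\nu^2K_1$, with
$$
K_0=40(1-\cos x)+16+3\cos(3\theta-x)-\cos3\theta-27\cos(\theta-x)+9\cos(\theta-2x),
$$
$$
K_1=-20\sin a_1\sin a_2-6\sin a_1\sin a_3+18\sin a_2\sin a_3 .
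$$

*Step 2: a lower bound for $K_0$.* Write $3-e^{-ix}=Re^{i\sigma}$ with $R>0$ and $|\sigma|<\pi/2$. Set $\psi:=\theta+\sigma-x$ and $\delta:=x-2\sigma$. Since
$$
3e^{-ix}-e^{-2ix}=Re^{i(\sigma-x)}\qquad\text{and}\qquad 3e^{-ix}-1=Re^{-i(\sigma+x)},
$$
we have
$$
K_0=40(1-\cos x)+16-9R\cos\psi+R\cos(3\psi+2\delta).
$$
We use the inequality $\cos(3\psi+2\delta)\ge\cos3\psi-2|\sin\delta|$ and the identity
$$
\cos3\psi-9\cos\psi=4(1-\cos\psi)^2(2+\cos\psi)-8 .
$$
They give
$$
K_0\ge40(1-\cos x)-8(R-2)-2R|\sin\delta|+4R(1-\cos\psi)^2 .
$$
From $R^2=4+6(1-\cos x)$ we get $R\ge2$ and $8(R-2)\le12(1-\cos x)$. Moreover
$$
R^2\sin\delta=\mathrm{Im}\big[e^{ix}(3-e^{ix})^2\big]=4\sin x\,(1-\cos x)(2-\cos x),
$$
so that $2R|\sin\delta|\le12(1-\cos x)$. Therefore
$$
K_0\ge16(1-\cos x)+8(1-\cos\psi)^2. \tag{III.1}
$$
Since $\psi=\theta$ when $x=0$, the function $K_0$ is positive on $\mathbb T^2\setminus\{(0,0)\}$.

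*Step 3: conclusion.* The Taylor expansion of $K_1$ at the origin begins with
$$
4\theta^2+4\theta x-18x^2\ge2\theta^2-20x^2 .
$$
Hence there is a neighbourhood of the origin, independent of $\nu$, on which $K_1\ge\theta^2-21x^2$ and, by (III.1), $K_0\ge4x^2$. There $K\ge x^2+\nu^2\theta^2$ as soon as $\nu^2\le1/7$. Outside this neighbourhood $K_0$ has a positive lower bound, and so does $K$ for small $\nu$. This proves (II.1). $\Box$

We fix from now on such a $\nu\in(0,1)$ and set $T:=2\pi/\nu$. Then
$$
X_0(\tau-T,\theta)=e^{-T}X_0(\tau,\theta). \tag{III.2}
$$

## IV. Proof of theorem I.1 for $N\ge7$

We first isolate the part of the argument which does not depend on the dimension.

**Lemma IV.1.** *Let $X:\mathbb C^*\to\mathbb R^N$ be a smooth conformal immersion such that*

*a) $X(\lambda z)=|\lambda|^\gamma X(z)$ for some $\lambda\in\mathbb C$ with $0<|\lambda|<1$ and some $0<\gamma<1$;*

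*b) $\Pi\circ X$ is a diffeomorphism of $\mathbb C^*$ for some linear map $\Pi:\mathbb R^N\to\mathbb C$;*

*c) there is a positive map $P$ such that each $JX(z)$ is a positive multiple of a value of $P$.*

*Set $X(0):=0$ and $\Gamma:=X(\partial D)$. Then the conclusions i), ii) and iii) of theorem I.1 hold for some elliptic norm $F$.*

**Proof of lemma IV.1.** By b), $X$ is an embedding which does not vanish on $\mathbb C^*$. Then ii) follows from a), and in particular $X\in\mathcal C(\Gamma)$. Let $F$ and $\phi$ be given by proposition II.1. By c) we have $F(JX)=\phi(JX)>0$, and lemma II.1 gives i).

We turn to iii). Since $w\ge1$ and $w\circ X=1$, the map $X$ and its compositions with automorphisms of $D$ are conformal minimizers for $wF$. Let $Z$ be any conformal minimizer for $wF$. Then
$$
\int_Dw(Z)F(JZ)=\int_D\phi(JX)=\int_D\phi(JZ),
$$
so $w(Z)F(JZ)=\phi(JZ)$ a.e. By conformality, $JZ\neq0$ wherever $\nabla Z\ne0$. Hence $w(Z)=1$ a.e. on $\{\nabla Z\neq0\}$. As $\nabla w=0$ on $\{w=1\}$, the function $w\circ Z$ has zero gradient. Its trace is 1, so $Z$ takes its values in $X(\overline D)$.

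Let $\Xi$ be the inverse of $\Pi\circ X$, extended by $\Xi(0)=0$. It satisfies $\Xi(|\lambda|^\gamma\zeta)=\lambda\,\Xi(\zeta)$, so it is locally Lipschitz on $\mathbb C$ because $\gamma<1$. Thus $f:=\Xi\circ\Pi\circ Z$ belongs to $W^{1,2}$, and $Z=X\circ f$.

Almost everywhere on $\{f\ne0\}$ we have $DZ=DX(f)\,Df$. There $Df$ is conformal, and $\det Df\ge0$ since $\phi(JZ)\ge0$. Almost everywhere on $\{f=0\}$ we have $Df=0$. By Weyl's lemma $f$ is holomorphic. Its trace is a continuous map of $\partial D$ to itself of degree one, so $f$ is a Blaschke product of degree one. $\Box$

Let now $N\ge7$ and $\gamma:=\alpha$. We define $X:\mathbb C^*\to\mathbb C^3\times\mathbb R\subset\mathbb R^N$ by
$$
X(re^{i\theta}):=r^\gamma\Big(e^{i\theta},\ \sqrt2\,r^{i\nu\gamma}e^{i\theta},\ r^{-i\nu\gamma}e^{2i\theta},\ h\Big),\qquad h:=\sqrt{7\gamma^{-2}-4-3\nu^2}.
$$
A direct computation gives
$$
|r\partial_rX|^2=\gamma^2(4+3\nu^2+h^2)\,r^{2\gamma}=7r^{2\gamma}=|\partial_\theta X|^2,\qquad r\partial_rX\cdot\partial_\theta X=\gamma(2\nu-2\nu)\,r^{2\gamma}=0 .
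$$
Hence $X$ is a conformal immersion. Condition a) holds with $\lambda=e^{-T/\gamma}$, and b) holds with $\Pi$ the first complex coordinate.

For c), write $X=e^\tau Y(\nu\tau,\theta)$, where $\tau=\gamma\log r$ and $Y=(e^{ia_1},\sqrt2e^{ia_2},e^{ia_3},h)$. Then $JX$ is a positive multiple of $P:=(Y+\nu\partial_xY)\wedge\partial_\theta Y$. There is a linear map sending $Y$ to $Y_0$, and hence $P$ to $P_0$. So $P$ is positive by proposition III.1 and remark II.1. Lemma IV.1 concludes the proof for $N\ge7$. $\Box$

## V. The proof of theorem I.1 in the general case

It remains to treat $N=6$. In the previous section the exponent was made small by stretching a seventh coordinate, which was positive on the surface. We shall see that it is enough to stretch a coordinate which is positive along a single loop around the singularity.

Let $l:=\mathrm{Re}(z_1+z_2-z_3/10)$ and $u:=l\circ X_0$. Consider in $\mathcal Z$ the two arcs
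$$
(\nu\tau,\theta)=(-s,s)\qquad\text{and}\qquad(\nu\tau,\theta)=(-s,0),\qquad 0\le s\le2\pi .
$$
They form a simple closed curve $\Sigma\subset\{\tau\le0\}$ which separates the two ends of $\mathcal Z$. On these arcs $e^{-\tau}u$ equals, respectively,
$$
1+\cos s-\tfrac1{10}\cos3s\qquad\text{and}\qquad1+\tfrac9{10}\cos s .
$$
Both functions are positive. For the first one, observe that $1+\cos s\ge1-\sqrt3/2>1/10$ whenever $\cos3s\ge0$. Thus $b:=\min_\Sigma u>0$.

Let $\chi$ be a smooth function equal to 0 on $(-\infty,b/3]$ and to 1 on $[2b/3,+\infty)$. Define $\varphi:=\chi(u)$ on the component of $\mathcal Z\setminus\Sigma$ which contains the end $\tau=-\infty$, and $\varphi:=1$ elsewhere. The function $\varphi$ is smooth. Since $u\to0$ as $\tau\to-\infty$, there is an integer $k\geq 1$ such that
$$
\varphi=0\ \text{ for }\tau\le-kT,\qquad\varphi=1\ \text{ for }\tau\ge0 .
$$

For $R>0$, let $L_R$ be a linear automorphism of $\mathbb R^6$ with $|L_Ry|^2=|y|^2+R^2l(y)^2$. The metric induced by $L_RX_0$ is $g_R=g_0+R^2du^2$, where $g_0$ is the metric induced by $X_0$. We have
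$$
|du|^2_{g_R}\,dvol_{g_R}=\frac{|du|_{g_0}^2}{\sqrt{1+R^2|du|^2_{g_0}}}\,dvol_{g_0}\le\frac{|du|_{g_0}}{R}\,dvol_{g_0}.
$$
The form $d\varphi$ is a bounded, compactly supported multiple of $du$. Hence, with $C_0$ independent of $R$,
$$
\int_{\mathcal Z}|d\varphi|^2_{g_R}\,dvol_{g_R}\le\frac{C_0}R. \tag{V.1}
$$

By (III.2), the translation by $T$ preserves the conformal class of $g_R$. Uniformizing the quotient torus, we obtain an orientation preserving conformal diffeomorphism $\Phi:(\mathcal Z,g_R)\to\mathbb C^*$ such that
$$
\Phi(\tau-T,\theta)=\lambda\,\Phi(\tau,\theta),\qquad0<|\lambda|<1 .
$$

We estimate $|\lambda|$. For $n\geq1$ let
$$
\varphi_n(\tau,\theta):=\frac1n\sum_{j=0}^{n-1}\varphi(\tau+jkT,\theta).
$$
The differentials of the terms are supported in non-overlapping annuli. By (V.1), the Dirichlet integral of $\varphi_n$ is at most $C_0/(nR)$. On the other hand, $\varphi_n\circ\Phi^{-1}$ vanishes for $|z|\le C_R^{-1}|\lambda|^{nk}$ and equals 1 for $|z|\ge C_R$, where $C_R$ does not depend on $n$. Comparing with the capacity of this round annulus gives
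$$
\frac{2\pi}{nk\log|\lambda|^{-1}+2\log C_R}\le\frac{C_0}{nR}.
$$
Letting $n\to\infty$ we obtain $\log|\lambda|^{-1}\ge2\pi R/(kC_0)$.

We choose $R$ so large that $\gamma:=T/\log|\lambda|^{-1}\le\alpha$, and we set $X:=L_R\circ X_0\circ\Phi^{-1}$. This conformal immersion satisfies the three hypotheses of lemma IV.1. Condition a) follows from (III.2). Condition b) holds with $\Pi=z_1\circ L_R^{-1}$, because the first component of $X_0$ is $e^{\tau+i\theta}$. Condition c) holds with $P=(L_R)_*P_0$. Theorem I.1 is proved. $\Box$

## VI. Proof of theorem I.2

We replace the torus $\mathbb T^2$ by a foliated manifold which contains a cylindrical leaf of exponential growth. The corresponding surface is then conformally an annulus of finite modulus rather than a punctured disc.

### VI.1 A foliated four-manifold

Let $e^{\pm t_0}$ be the eigenvalues of $\begin{pmatrix}2&1\\1&1\end{pmatrix}$. In a basis of eigenvectors, $\mathbb Z^2$ becomes a lattice $\mathcal L\subset\mathbb R^2$. It is invariant under $(y_1,y_2)\mapsto(e^{-t_0}y_1,e^{t_0}y_2)$ and meets the coordinate axes only at $0$. Let $M$ be the quotient of $\mathbb R^2/\mathcal L\times\mathbb R\times\mathbb R/2\pi\mathbb Z$ by
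$$
(y_1,y_2,t,\rho)\longmapsto(e^{-t_0}y_1,\ e^{t_0}y_2,\ t+t_0,\ \rho).
$$
This is a closed 4-manifold. The vector fields
$$
U:=e^{-t}\cos\rho\ \partial_{y_1}+e^t\sin\rho\ \partial_{y_2},\qquad V:=\partial_t-\sin2\rho\ \partial_\rho
$$
descend to $M$. They are everywhere independent and satisfy
$$
[V,U]=-\cos2\rho\ U. \tag{VI.1}
$$
We set $\kappa:=3/4$ and $Af:=Vf-\kappa f$.

**Proposition VI.1.** *There is a smooth map $Y_1:M\to\mathbb R^{N_1}$, for some $N_1$, such that $AY_1\wedge UY_1$ is positive.*

### VI.2 Construction of a positive Gauss map

For $f\in C^\infty(M,\mathbb R^4)$ let
$$
K[f](x,y):=\det\big(Af(x),Uf(x),Af(y),Uf(y)\big),
$$
and let $\mathcal K$ be the linear span of these functions on $M\times M$. It suffices to find $K=\sum_ic_iK[f^i]\in\mathcal K$ with $K\ge c\,d^2$. Indeed, we can then take $Y_1=(f^1,f^2,\dots)$ and $\Psi=\sum_ic_i\,\mathrm{vol}_i$, where $\mathrm{vol}_i$ is the volume form of the $i$-th copy of $\mathbb R^4$.

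We begin near the diagonal.

**Lemma VI.1.** *There exists $K_*\in\mathcal K$ such that $K_*\ge c\,d^2$ in a neighbourhood of the diagonal.*

**Proof of lemma VI.1.** Subtracting the first two columns from the last two, we see that $K[f]$ vanishes to second order on the diagonal. Its leading term at $x$ is the quadratic form
$$
Q[f](v)=\det(Af,\,Uf,\,\partial_vAf,\,\partial_vUf),\qquad v\in T_xM .
$$
We need a linear combination of such forms which is positive definite at every point.

For smooth real functions $\chi,a,b$, take $f_k:=k^{-3/2}\chi\,(\cos ka,\sin ka,\cos kb,\sin kb)$. As $k\to\infty$, only the terms in which every derivative falls on the oscillating factor survive. We obtain, uniformly on $M$,
$$
Q[f_k]\longrightarrow-\chi^4\,(Va\,Ub-Ua\,Vb)^2\,da\,db .
$$

Fix $x_0\in M$. The pairs of covectors $(da,db)$ at $x_0$ with $Va\,Ub\ne Ua\,Vb$ are dense, so their products span all the quadratic forms on $T_{x_0}M$. Hence a finite linear combination of the forms $(Va\,Ub-Ua\,Vb)^2\,da\,db$ is positive definite near $x_0$. Multiply it by $\chi^4$, where $\chi$ is supported in that neighbourhood and $\chi(x_0)\neq0$. By compactness, a finite sum of such terms is positive definite on $M$. The same is then true of the corresponding combination of the $Q[f_k]$ for large $k$. $\Box$

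Away from the diagonal we use the fact that, with the weight $e^{-2\kappa t}$, every 2-form along the leaves is almost exact. This is a weighted form of a principle of Sullivan [Su], which we prove directly. For $h=(h_1,h_2)\in C^\infty(M,\mathbb R^2)$ set
$$
\mathcal Dh:=(V-2\kappa+\cos2\rho)\,h_1-Uh_2 .
$$

We call *box* a coordinate cube $B\subset M$, with coordinates $(u_1,\dots,u_4)$ centered at $0$ and defined near $\overline B$, in which $V=\partial_{u_1}$ and $mU=\partial_{u_2}$. Here $m$ is a positive function with $Vm=m\cos2\rho$. Every point has arbitrarily small box neighbourhoods, because $[V,mU]=0$ by (VI.1).

**Lemma VI.2.** *Let $B$ be a box, $B'\subset B$ a compact set, $b\in C^\infty(M)$ a function vanishing on $B$, and $\eta>0$. There exists $h$ vanishing on $B'$ such that $|\mathcal Dh-b|\le\eta$ on $M$.*

**Proof of lemma VI.2.** Let $\Phi_s$ be the flow of $V$ and let $p:=2\kappa-\cos2\rho\ge1/2$. The functions
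$$
b_s:=\exp\Big(-\int_0^sp\circ\Phi_\sigma\,d\sigma\Big)\,b\circ\Phi_s
$$
satisfy $\partial_sb_s=(V-p)b_s$ and $|b_s|\le Ce^{-s/2}$ for $s\geq0$. Hence $h:=(-\int_0^Rb_s\,ds,\ 0)$ satisfies $\mathcal Dh=b-b_R$.

We now correct $h$ inside $B$. There we identify $h$ with the 1-form
$$
\beta:=e^{-2\kappa u_1}(h_2\,du_1+mh_1\,du_2).
$$
If $d'$ is the exterior derivative in the variables $(u_1,u_2)$, then
$$
d'\beta=e\,du_1\wedge du_2,\qquad e:=e^{-2\kappa u_1}m\,\mathcal Dh .
$$
Since $b=0$ on $B$, we have $|e|\le Ce^{-R/2}$. Let $\beta':=(\int_0^{u_1}e)\,du_2$. The form $\beta-\beta'$ is $d'$-closed, so it equals $d'g$ for a smooth function $g$ on $B$.

Fix $\chi\in C_c^\infty(B)$ equal to 1 near $B'$, and replace $\beta$ by $\beta-d'(\chi g)-\chi\beta'$. The new $h$ vanishes on $B'$, and $\mathcal Dh$ has changed by at most $Ce^{-R/2}$. It remains to take $R$ large. $\Box$

We write $(a\otimes b)(x,y):=a(x)b(y)$.

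**Lemma VI.3.** *Let $a,b\in C^\infty(M)$ have disjoint supports, and let $\eta>0$. There exists $K\in\mathcal K$ such that*
$$
|K-a\otimes b-b\otimes a|\le\eta\,d^2 .
$$

**Proof of lemma VI.3.** Set $\{f,g\}:=Af\,Ug-Uf\,Ag$. From (VI.1) one gets
$$
\{f,g\}=\mathcal D(f\,Ug,\ f\,Ag).
$$
Near any point we can choose $g_1,g_2$ such that the vectors $(Ug_i,Ag_i)$ form a basis of $\mathbb R^2$. Using a partition of unity, we deduce that if $h$ is supported in an open set $O$, then $\mathcal Dh$ is a finite sum of brackets $\{f,g\}$ with $f,g\in C_c^\infty(O)$.

If $f_1,f_2$ and $f_3,f_4$ are supported in two disjoint sets, then
$$
K[(f_1,f_2,f_3,f_4)]=\{f_1,f_2\}\otimes\{f_3,f_4\}+\{f_3,f_4\}\otimes\{f_1,f_2\}.
$$
Consequently,
$$
\mathcal Dk\otimes\mathcal Dh+\mathcal Dh\otimes\mathcal Dk\in\mathcal K\qquad\text{whenever }\ \mathrm{supp}\,k\cap\mathrm{supp}\,h=\emptyset. \tag{VI.2}
$$

By a partition of unity we may assume that $a$ is supported in a box $B$ on which $b=0$. Fix a compact neighbourhood $B'\subset B$ of $\mathrm{supp}\,a$. Lemma VI.2 gives $h$ vanishing on $B'$ with $\mathcal Dh-b$ as small as we wish. The function $a\otimes(b-\mathcal Dh)$ vanishes on a neighbourhood of the diagonal which does not depend on $h$. We can therefore arrange that
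$$
|a\otimes b-a\otimes\mathcal Dh|\le\tfrac\eta4\,d^2 .
$$

Keeping $h$ fixed, write it as a finite sum $\sum_jh^j$, where $h^j$ is supported in a box $B_j$ on which $a=0$. Fix compact neighbourhoods $B_j'\subset B_j$ of $\mathrm{supp}\,h^j$. Lemma VI.2 gives $k^j$ vanishing on $B_j'$ with $\mathcal Dk^j-a$ as small as we wish. For the same reason as before, we can arrange that
$$
\Big|a\otimes\mathcal Dh-\sum_j\mathcal Dk^j\otimes\mathcal Dh^j\Big|\le\tfrac\eta4\,d^2 .
$$
The supports of $k^j$ and $h^j$ are disjoint. We conclude by symmetrizing and using (VI.2). $\Box$

**Proof of proposition VI.1.** Let $K_*$ be given by lemma VI.1. The complement of an open neighbourhood of the diagonal is compact. So there are finitely many pairs $a_i,b_i$ of non-negative smooth functions with disjoint supports such that
$$
K_*+\sum_i(a_i\otimes b_i+b_i\otimes a_i)\ge c\,d^2\qquad\text{on }M\times M .
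$$
Applying lemma VI.3 to each pair with $\eta$ small, we obtain $K\in\mathcal K$ with $K\ge\frac c2\,d^2$. $\Box$

### VI.3 The conformal minimizer

Choose a primitive vector $(v_1,v_2)\in\mathcal L$. Define $\ell(t)>0$ and $\rho(t)$ by
$$
\ell e^{i\rho}=v_1e^t+iv_2e^{-t}.
$$
Then $\rho'=-\sin2\rho$, and $\ell$ is comparable to $e^t$ for $t\ge0$. The map
$$
\iota(t,s):=(sv_1,\ sv_2,\ t,\ \rho(t)),\qquad t\ge0,\ s\in\mathbb R/\mathbb Z,
$$
takes values in $M$ and satisfies $\partial_t\iota=V$ and $\partial_s\iota=\ell\,U$.

Let $E\subset D$ be a Jordan arc. There are $r_0\in(0,1)$ and a biholomorphic map
$$
f:\{r_0<|\zeta|<1\}\longrightarrow D\setminus E
$$
which extends analytically across the unit circle and maps it diffeomorphically onto itself. Since $E$ is locally connected, Carathéodory's theorem shows that $f$ also extends continuously to the inner circle, which it maps onto $E$. Define $a>0$ by
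$$
2\pi a\int_0^\infty\frac{dt}{\ell}=\log r_0^{-1}.
$$

We complete $Y_1$ to a map $Y=(Y_1,Y_2)$ such that, for a large constant $R$,
$$
|AY|^2=Ra^2,\qquad|UY|^2=R,\qquad AY\cdot UY=0. \tag{VI.3}
$$
If $|Y_2|=1$, these equations read
$$
|VY_2|^2=Ra^2-\kappa^2-|AY_1|^2,\qquad|UY_2|^2=R-|UY_1|^2,\qquad VY_2\cdot UY_2=-AY_1\cdot UY_1 .
$$
For $R$ large they prescribe a positive definite metric on the plane field spanned by $U$ and $V$. We extend it to a Riemannian metric on $M$.

By Nash's theorem [Na], every smooth closed Riemannian 4-manifold has a smooth isometric embedding into an arbitrarily small ball of $\mathbb R^{46}$. A small ball of $\mathbb R^{46}$ embeds isometrically into a flat torus in the unit sphere of $\mathbb C^{46}$. This provides an embedding $Y_2$ with $|Y_2|=1$ for which (VI.3) holds. We set $N_0:=N_1+92$, which does not depend on $E$, and regard $Y$ as a map into $\mathbb R^N$.

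By proposition VI.1 and remark II.1, the map $P:=AY\wedge UY$ is positive. Let $F$ and $\phi$ be given by proposition II.1. The surface
$$
\widetilde X(t,s):=e^{-\kappa t}\,Y(\iota(t,s))
$$
satisfies $\partial_t\widetilde X\wedge\partial_s\widetilde X=e^{-2\kappa t}\ell\ P\circ\iota$. By (VI.3), its induced metric is
$$
Re^{-2\kappa t}\ell^2\,(d\sigma^2+ds^2),\qquad\sigma(t):=a\int_0^t\ell^{-1}.
$$
Thus $\zeta:=e^{-2\pi(\sigma+is)}$ is a positively oriented conformal coordinate, and it ranges over $\{r_0<|\zeta|\le1\}$. The choice $\kappa=3/4$ has two consequences. The area of $\widetilde X$ is finite, since $e^{-2\kappa t}\ell\le Ce^{-t/2}$. On the other hand,
$$
|\nabla_\zeta\widetilde X|\ge c\,e^{t/4}\longrightarrow+\infty\qquad\text{as }|\zeta|\to r_0. \tag{VI.4}
$$

Define $X:=\widetilde X\circ f^{-1}$ on $\overline D\setminus E$ and $X:=0$ on $E$. This map is continuous. On $\overline D\setminus E$ it is a smooth conformal immersion with finite Dirichlet energy. The truncations $(|X|-\varepsilon)_+X/|X|$ are Lipschitz, have bounded energy and converge uniformly to $X$. Hence $X\in W^{1,2}(D)$, and $\nabla X=0$ a.e. on $E$.

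The restriction of $X$ to $\partial D$ parametrizes a smooth Jordan curve $\Gamma$, because $(v_1,v_2)$ is primitive and $Y$ is an embedding. We have $F(JX)=\phi(JX)$ a.e., so $X$ is a conformal minimizer by lemma II.1.

Finally, suppose that $X$ is Lipschitz near a point of $E$. Then $|\nabla_\zeta\widetilde X|\le C|f'|$ near an open arc of the circle $|\zeta|=r_0$. By (VI.4), the holomorphic function $1/f'$ extends continuously by $0$ to this arc. By the reflection principle it vanishes identically, which is absurd. Theorem I.2 is proved. $\Box$

## References

[DR] A. De Rosa, *Lectures on existence and regularity of anisotropic minimal surfaces*, arXiv:2608.10275.

[Gh] M. Ghomi, *The problem of optimal smoothing for convex functions*, Proc. Amer. Math. Soc. 130 (2002), 2255–2259.

[HL] R. Harvey, H. B. Lawson, *Calibrated geometries*, Acta Math. 148 (1982), 47–157.

[HM1] S. Hildebrandt, H. von der Mosel, *On two-dimensional parametric variational problems*, Calc. Var. PDE 9 (1999), 249–267.

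[HM2] S. Hildebrandt, H. von der Mosel, *Plateau's problem for parametric double integrals: I. Existence and regularity in the interior*, Comm. Pure Appl. Math. 56 (2003), 926–955.

[HM3] S. Hildebrandt, H. von der Mosel, *Dominance functions for parametric Lagrangians*, in: Geometric Analysis and Nonlinear Partial Differential Equations, Springer, 2003, 297–326.

[IVV] T. Iwaniec, G. Verchota, A. Vogel, *The failure of rank-one connections*, Arch. Ration. Mech. Anal. 163 (2002), 125–169.

[LW] A. Lytchak, S. Wenger, *Area minimizing discs in metric spaces*, Arch. Ration. Mech. Anal. 223 (2017), 1123–1182.

[Mo1] C. B. Morrey, *The parametric variational problem for double integrals*, Comm. Pure Appl. Math. 14 (1961), 569–575.

[Mo2] C. B. Morrey, *Multiple Integrals in the Calculus of Variations*, Springer, 1966.

[MoS] C. Mooney, O. Savin, *Some singular minimizers in low dimensions in the calculus of variations*, Arch. Ration. Mech. Anal. 221 (2016), 1–22.

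[MuS] S. Müller, V. Šverák, *Convex integration for Lipschitz mappings and counterexamples to regularity*, Ann. of Math. 157 (2003), 715–742.

[Na] J. Nash, *The imbedding problem for Riemannian manifolds*, Ann. of Math. 63 (1956), 20–63.

[Ne] J. Nečas, *Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity*, in: Theory of Nonlinear Operators, Akademie-Verlag, 1977, 197–206.

[Os] W. F. Osgood, *A Jordan curve of positive area*, Trans. Amer. Math. Soc. 4 (1903), 107–112.

[SSA] R. Schoen, L. Simon, F. J. Almgren, *Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals*, Acta Math. 139 (1977), 217–265.

[Su] D. Sullivan, *Cycles for the dynamical study of foliated manifolds and complex manifolds*, Invent. Math. 36 (1976), 225–255.

[Sv] V. Šverák, *On Tartar's conjecture*, Ann. Inst. H. Poincaré Anal. Non Linéaire 10 (1993), 405–412.

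[SY1] V. Šverák, X. Yan, *A singular minimizer of a smooth strongly convex functional in three dimensions*, Calc. Var. PDE 10 (2000), 213–221.

[SY2] V. Šverák, X. Yan, *Non-Lipschitz minimizers of smooth uniformly convex functionals*, Proc. Natl. Acad. Sci. USA 99 (2002), 15269–15276.

[Sz] L. Székelyhidi, *The regularity of critical points of polyconvex functionals*, Arch. Ration. Mech. Anal. 172 (2004), 133–152.

[Wh] B. White, *Existence of smooth embedded surfaces of prescribed genus that minimize parametric even elliptic functionals on 3-manifolds*, J. Differential Geom. 33 (1991), 413–443.
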